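\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\LL{{\mathscr L}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{\bf Sharp Non-perturbative Bounds for the Heat Kernel\\ in Inhomogeneous Gauge Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat kernel of a Laplace type operator coupled to an arbitrary
smooth periodic gauge field, Abelian or not, on Euclidean space of any
dimension. We prove that its trace per unit volume is bounded below, at every
time, by Schwinger's constant-field expression evaluated at the root mean square
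field strength. The field need not be weak or slowly varying. The bound is sharp
in every even dimension, and a refinement for Abelian fields is sharp in every
dimension. Only covariantly constant fields give equality. In four dimensions it
follows that the constant self-dual field maximizes the one-loop scalar
effective action at fixed Yang--Mills action. The proof rests on a monotonicity
formula for the heat trace along the Yang--Mills flow. We also prove the
Berezin--Li--Yau inequality, with the semiclassical constant and the optimal
exponent, for all self-dual Yang--Mills fields in four dimensions.
\end{abstract}

%=================================================================
\section{Introduction}

The one-loop effective action of a charged field is determined by the heat
kernel of a covariant Laplacian. When the gauge field $F$ is constant, this
kernel was computed by Schwinger \cite{schwinger}. Its diagonal differs from the
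free one by the factor
\begin{equation}\label{J}
J(t)=\det\left(\frac{tiF}{\sinh(tiF)}\right)^{1/2}.
\end{equation}
Strong backgrounds that are not homogeneous are usually treated by expanding
around this solution. Avramidi and Fucci \cite{AF} constructed such an expansion
for a parallel $U(1)$ field, with the Riemann curvature and a non-Abelian
curvature as perturbations. Its leading term is (\ref{J}), and its coefficients
are exact in $tF$. Derivative expansions of the Heisenberg--Euler Lagrangian
\cite{dunne} are of the same kind.

These expansions are asymptotic. The effective action, however, involves all
values of $t$, and a general field varies on its own magnetic length scale. One
would like to know what the constant-field formula says about such a field.

The basic non-perturbative fact is the diamagnetic inequality \cite{HSU}: a gauge
field can only lower the heat kernel. For planar fields bounded below by a
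positive constant, Loss and Thaller \cite{LT} obtained optimal upper bounds.
Leschke, Ruder and Warzel \cite{LRW} proved monotonicity in the field for certain
fields of constant direction. We know of no earlier sharp answer to the question
of \emph{how much} a field of given Yang--Mills action can lower the heat trace.
Our first result answers it in flat space of even dimension. The extremal fields
are covariantly constant, and (\ref{J}) becomes an exact bound for all other
fields.

A second question is whether diamagnetism holds for sums of eigenvalues, that is,
for spinless fermions. This is the problem of extending the inequality of Berezin
\cite{berezin} and Li and Yau \cite{LY} to gauge fields. Laptev and Weidl
\cite{LW} proved the semiclassical bound for Riesz means of order
$\gamma\ge 3/2$ and arbitrary magnetic fields. Erd\H{o}s, Loss and Vougalter
\cite{ELV} proved it for $\gamma\ge 1$ and constant fields. Frank, Loss and Weidl
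\cite{FLW} showed that it fails for $\gamma<1$ in the plane. For variable fields
the range $1\le\gamma<3/2$ was left open (see \cite{weidl}). At $\gamma=1$ the
operator-valued inequality of Read and Schulz \cite{RS}, combined with \cite{LW},
gives the bound with an excess factor $2/\sqrt3$. See also \cite{comp} for recent
work on Lieb--Thirring inequalities below the exponent $3/2$. Our second result
settles the problem for self-dual fields in four dimensions, in particular for
all instantons.

The proofs use several known ideas. The concavity step in Section 4 is a form of
the Falk--Bruch inequality \cite{FB,DLS}. Deforming an operator monotonically to
its semiclassical limit is an idea of Stubbe \cite{stubbe}, and coupling a
geometric flow to a linear heat equation is familiar from Perelman's work
\cite{perelman}. The passage to large matrices in Section 5 is a version of
quenched reduction \cite{EK,GK}. Section 6 combines the trace identity of Harrell
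and Stubbe \cite{HS} with the factorization of the Laplacian in a self-dual field
\cite{BCCL}. Without a gauge field, a related Bessel inequality appears in
\cite{WX}, and a proof of the planar Li--Yau inequality from a trace identity
appears in \cite{speciel}.

%=================================================================
\section{Setup of the Problem}

Let $M=\RR^n/\Lambda$ be a flat torus, $n\ge2$. Let ${\cal S}$ be a Hermitian
vector bundle of rank $N$ over $M$, of arbitrary topology, with a smooth unitary
connection $\nabla$. We use orthonormal coordinates and write all sums
explicitly. The total curvature is defined by
\begin{equation}
[\nabla_\mu,\nabla_\nu]=iF_{\mu\nu},
\end{equation}
so that $F_{\mu\nu}$ are Hermitian endomorphisms. We consider the operator
\begin{equation}
\LL=-\sum_\mu\nabla_\mu\nabla_\mu+V,
\end{equation}
where $V$ is a smooth Hermitian endomorphism. The mean of an endomorphism $X$ is
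\begin{equation}
\langle X\rangle=\frac{1}{N\vol M}\int_M dx\,\tr X .
\end{equation}
Let $U(t|x,x')$ be the heat kernel of the lift of $\LL$ to $\RR^n$, and let
$U^{\rm diag}(t)$ be its diagonal. We study the normalized heat trace
\begin{equation}
W(t)=(4\pi t)^{n/2}\,\langle U^{\rm diag}(t)\rangle .
\end{equation}
If $V=0$, then $W\le1$. If, in addition, the field is Abelian and constant, then
$W=J$.

We measure the field by the non-negative symmetric $n\times n$ matrix $B$ and the
number $b\ge0$ given by
\begin{equation}
(B^2)_{\mu\nu}=\sum_\alpha\langle F_{\mu\alpha}F_{\nu\alpha}\rangle,
\qquad
b^2=\frac1n\sum_{\mu,\nu}\langle F_{\mu\nu}^2\rangle .
\end{equation}
Thus $b^2$ is proportional to the Yang--Mills action per unit volume. For a
constant Abelian field, $B^2=(iF)^2$.

\begin{theorem}\label{thm1}
Let $t>0$.

{\rm (a)} For every connection, of any rank and in any dimension,
\begin{equation}\label{main}
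W(t)\ge e^{-t\langle V\rangle}\left(\frac{tb}{\sinh tb}\right)^{n/2}.
\end{equation}
When $V=0$, equality holds if and only if $\nabla F=0$ and
$\sum_\alpha F_{\mu\alpha}F_{\nu\alpha}=b^2\delta_{\mu\nu}$.

{\rm (b)} For $N=1$,
\begin{equation}\label{mainab}
W(t)\ge e^{-t\langle V\rangle}\det\left(\frac{tB}{\sinh tB}\right)^{1/2}.
\end{equation}
When $V=0$, equality holds if and only if $F$ is constant.
\end{theorem}

Since $\sinh x\le xe^{x^2/6}$, for $V=0$ we obtain
\begin{equation}\label{a2}
0\le 1-W(t)\le\frac{t^2}{12}\sum_{\mu,\nu}\langle F_{\mu\nu}^2\rangle .
\end{equation}
The right-hand side is the first non-zero term in the short time expansion of
$1-W$. That term therefore bounds the whole effect of the field at all times.

For $n=4$ and $V=0$, the renormalized one-loop effective action per unit volume
of a complex scalar multiplet of mass $m>0$ is
\begin{equation}
\Gamma=-\frac{N}{(4\pi)^2}\int_0^\infty\frac{dt}{t^3}\,e^{-m^2t}
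\left[W(t)-1+\frac{t^2b^2}{3}\right].
\end{equation}
The expression in brackets is $O(t^3)$ as $t\to0$. Integrating (\ref{main}) gives
the following.

\begin{corollary}
For every periodic gauge field on $\RR^4$ and every mass $m>0$,
\begin{equation}
\Gamma\le-\frac{N}{(4\pi)^2}\int_0^\infty\frac{dt}{t^3}\,e^{-m^2t}
\left[\left(\frac{tb}{\sinh tb}\right)^2-1+\frac{t^2b^2}{3}\right].
\end{equation}
Equality holds exactly for the fields described in Theorem \ref{thm1}(a).
\end{corollary}

The right-hand side is the Heisenberg--Euler--Weisskopf Lagrangian of a constant
self-dual field of strength $b$.

For the second result no periodicity is needed. Let $\Omega\subset\RR^4$ be an
open set of finite volume, carrying a Hermitian bundle of rank $N$ with a smooth
unitary connection. Let $\LL_\Omega$ be the Friedrichs extension of
$-\sum_\mu\nabla_\mu\nabla_\mu$ from smooth compactly supported sections.

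\begin{theorem}\label{thm2}
If $F$ is self-dual or anti-self-dual, then for every $z>0$
\begin{equation}\label{BLY}
\Tr\,(z-\LL_\Omega)_+\le\frac{N\vol\Omega}{96\pi^2}\,z^3 .
\end{equation}
The constant is optimal. The corresponding semiclassical bound for
$\Tr\,(z-\LL_\Omega)_+^\gamma$ fails in this class of fields for every
$0\le\gamma<1$.
\end{theorem}

By superposition in $z$,
\begin{equation}
\Tr f(\LL_\Omega)\le \frac{N\vol\Omega}{(2\pi)^{4}}\int_{\RR^4}d\xi\,f(|\xi|^2)
\end{equation}
for every convex function $f$ that tends to zero at infinity. In particular, the
pressure of an ideal spinless Fermi gas in a self-dual field never exceeds its
free infinite-volume value, at any temperature and chemical potential.

%=================================================================
\section{Algebraic Framework}

\subsection{Bloch Decomposition}

For $\xi\in\RR^n$ we introduce the operators
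\begin{equation}
\Pi_\mu=-i\nabla_\mu+\xi_\mu
\end{equation}
acting on sections over $M$. Let $\Lambda^*$ be the lattice of vectors $k$ for
which $e^{ik\cdot x}$ is periodic, and let $M^*=\RR^n/\Lambda^*$. A shift of $\xi$
by $k\in\Lambda^*$ amounts to conjugation by $e^{ik\cdot x}$. Hence the traces of
operators built from $\Pi_\mu$ and endomorphisms are functions on $M^*$. We put
\begin{equation}
{\cal T}X=\frac{1}{N(2\pi)^n}\int_{M^*}d\xi\,\Tr X .
\end{equation}
The heat kernel of $\LL(\xi)=\sum_\mu\Pi_\mu^2+V$ is
\[
\sum_{\ell\in\Lambda}e^{-i\xi\cdot(x+\ell-x')}U(t|x+\ell,x').
\]
On the diagonal, integration over $\xi$ leaves only the term $\ell=0$. Therefore
\begin{equation}\label{bloch}
{\cal T}e^{-t\LL(\xi)}=(4\pi t)^{-n/2}W(t).
\end{equation}

The derivations $\delta_\mu X=i[\Pi_\mu,X]$ act as covariant derivatives on
endomorphisms, and $\delta_\mu\Pi_\nu=F_{\mu\nu}$. For $\tau>0$ and a smooth
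Hermitian endomorphism $Q$ we define
\begin{equation}
K=\tau\sum_\mu\Pi_\mu^2+Q,\qquad Z={\cal T}e^{-K},\qquad
\EE X=Z^{-1}{\cal T}\left(Xe^{-K}\right).
\end{equation}
With $G_\mu=\sum_\nu F_{\mu\nu}^2$, the Leibniz rule gives
\begin{equation}\label{ward}
[\Pi_\mu,[K,\Pi_\mu]]=\delta_\mu^2K
=\tau\sum_\nu\{\Pi_\nu,\nabla_\mu F_{\mu\nu}\}+2\tau G_\mu+\nabla_\mu^2Q ,
\end{equation}
where the braces denote the anticommutator.

\subsection{Sum Rules}

We will use the function
\begin{equation}
\chi(y)=\sqrt y\coth\sqrt y=1+\sum_{l=1}^\infty\frac{2y}{y+\pi^2l^2},
\qquad y\ge0 .
\end{equation}
The series shows that $\chi$ is smooth and strictly concave, with
$0<\chi'\le\chi'(0)=1/3$.

For each $\xi$, let $\kappa_j$ be the eigenvalues of $K$, and let $\Pi_{\mu,jk}$ be
the matrix elements of $\Pi_\mu$ in an orthonormal eigenbasis. Put
$p_j=e^{-\kappa_j}/[N(2\pi)^nZ]$. We define positive measures $m_\mu$ on $\RR$ by
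\begin{equation}\label{measure}
\int dm_\mu\, f(\omega)=2\tau\int_{M^*}d\xi\sum_{j,k}|\Pi_{\mu,jk}|^2\,
\frac{p_j-p_k}{\kappa_k-\kappa_j}\,
f\left(\frac{\kappa_k-\kappa_j}{2}\right).
\end{equation}
The quotient is understood as $p_j$ when $\kappa_j=\kappa_k$. The Sobolev norms of
the eigensections grow polynomially in the eigenvalue, so all series below
converge absolutely, with bounds uniform in $\xi$.

\begin{lemma}\label{lem1}
Each $m_\mu$ is a probability measure, and
\begin{equation}\label{moments}
\int dm_\mu\,\chi(\omega^2)=2\tau\,\EE\,\Pi_\mu^2,\qquad
\int dm_\mu\,\omega^2=\frac\tau2\,\EE\,\delta_\mu^2K .
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial K/\partial\xi_\mu=2\tau\Pi_\mu$, Duhamel's formula gives
\[
\frac{\partial}{\partial\xi_\mu}\Tr\left(\Pi_\mu e^{-K}\right)
=\Tr e^{-K}-2\tau\sum_{j,k}|\Pi_{\mu,jk}|^2\,
\frac{e^{-\kappa_j}-e^{-\kappa_k}}{\kappa_k-\kappa_j}.
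\]
The left-hand side integrates to zero over $M^*$. Hence $m_\mu$ has mass one.
For $\omega=(\kappa_k-\kappa_j)/2$ we have
\[
\frac{p_j-p_k}{\kappa_k-\kappa_j}\,\omega\coth\omega=\frac{p_j+p_k}{2},
\]
which gives the first identity. The second follows from
\[
\EE\,[\Pi_\mu,[K,\Pi_\mu]]
=\int_{M^*}d\xi\sum_{j,k}|\Pi_{\mu,jk}|^2(p_j-p_k)(\kappa_k-\kappa_j).
\qedhere
\]
\end{proof}

%=================================================================
\section{The Monotonicity Formula}

By concavity of $\chi$, Lemma \ref{lem1} bounds the kinetic energy by the
expectation of (\ref{ward}). Two things keep this from being a bound by the
Yang--Mills action. The first term of (\ref{ward}) couples the derivative of the
field to the induced current. The second term is averaged against a density that
is not uniform. We cancel the first by letting the connection depend on $\tau$,
and we deal with the second by letting $Q$ depend on $\tau$.

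Fix numbers $b_1,\dots,b_n\ge0$ and put
\begin{equation}
y_\mu=\tau^2b_\mu^2,\qquad c_\mu(\tau)=\tfrac14\chi'(y_\mu)>0 .
\end{equation}
Consider smooth families $\nabla(\tau)=\nabla+ia(\tau)$ and $Q(\tau)$, and the
equations
\begin{align}
-\partial_\tau a_\nu&=\sum_\mu c_\mu\nabla_\mu F_{\mu\nu},\label{flowA}\\
-\partial_\tau Q&=\sum_\mu c_\mu\left[\nabla_\mu^2Q+2\tau\left(G_\mu-b_\mu^2\right)\right].
\label{flowQ}
\end{align}
Here $\nabla_\mu$, $F_{\mu\nu}$ and $G_\mu$ refer to the connection $\nabla(\tau)$.
We define $K$ and $Z(\tau)$ using $\nabla(\tau)$ and $Q(\tau)$, and set
\begin{equation}
\Phi(\tau)=Z(\tau)\prod_\mu\left(\frac{4\pi\sinh\tau b_\mu}{b_\mu}\right)^{1/2}.
\end{equation}
For $b_\mu=0$ the factor is $(4\pi\tau)^{1/2}$.

\begin{proposition}\label{prop1}
At every $\tau>0$ at which (\ref{flowA}) and (\ref{flowQ}) hold,
\begin{equation}\label{mono}
\frac{d}{d\tau}\log\Phi=\frac1{2\tau}\sum_\mu\int dm_\mu
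\left[\chi(y_\mu)+\chi'(y_\mu)(\omega^2-y_\mu)-\chi(\omega^2)\right]\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
Differentiation gives
\[
\frac{d}{d\tau}\log\Phi
=\sum_\mu\left(\frac{\chi(y_\mu)}{2\tau}-\EE\,\Pi_\mu^2\right)
-\EE\Big(\tau\sum_\nu\{\Pi_\nu,\partial_\tau a_\nu\}+\partial_\tau Q\Big).
\]
By (\ref{flowA}), (\ref{flowQ}) and (\ref{ward}), the last term, with its sign,
equals
\[
\sum_\mu c_\mu\left(\EE\,\delta_\mu^2K-2\tau b_\mu^2\right)
=\sum_\mu\frac{\chi'(y_\mu)}{2\tau}\int dm_\mu\,(\omega^2-y_\mu).
\]
Here we used the second identity in (\ref{moments}). The first identity now gives
(\ref{mono}). The integrand is non-negative because $\chi$ is concave.
\end{proof}

We solve the equations in the direction of \emph{decreasing} $\tau$, starting from
the given operator at $\tau=t$. In this direction (\ref{flowQ}) is a forward heat
equation. When all $b_\mu$ are equal, (\ref{flowA}) is the Yang--Mills gradient
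flow with a change of time.

\begin{proposition}\label{prop2}
Suppose that (\ref{flowA}) has a smooth solution on $[0,t]$ with $a(t)=0$. Then
\begin{equation}\label{refined}
\log W(t)\ge-t\langle V\rangle
+\frac12\sum_\mu\log\frac{tb_\mu}{\sinh tb_\mu}
+2\int_0^t d\tau\,\tau\sum_\mu c_\mu\left(b_\mu^2-\langle G_\mu(\tau)\rangle\right).
\end{equation}
\end{proposition}

\begin{proof}
In the variable $t-\tau$, equation (\ref{flowQ}) is a linear uniformly parabolic
system with smooth coefficients. It has a smooth Hermitian solution on $[0,t]$
with $Q(t)=tV$. Since $\langle\nabla_\mu^2Q\rangle=0$,
\begin{equation}\label{meanQ}
\langle Q(0)\rangle=t\langle V\rangle
+2\int_0^t d\tau\,\tau\sum_\mu c_\mu\left(\langle G_\mu(\tau)\rangle-b_\mu^2\right).
\end{equation}
By (\ref{bloch}),
\begin{equation}\label{Phit}
\Phi(t)=W(t)\prod_\mu\left(\frac{\sinh tb_\mu}{tb_\mu}\right)^{1/2}.
\end{equation}

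Let $Z_0$ and $\EE_0$ be defined in the same way as $Z$ and $\EE$, with $Q$
replaced by zero. The Peierls--Bogoliubov inequality gives
$Z\ge Z_0\exp(-\EE_0Q)$. The connections $\nabla(\tau)$, $0\le\tau\le t$, form a
compact family in $C^\infty$. Hence the diagonal at time $\tau$ of the heat kernel
of $\nabla(\tau)$ on $\RR^n$ is $(4\pi\tau)^{-n/2}(1+o(1))$ as $\tau\to0$,
uniformly in $x$. It follows that $(4\pi\tau)^{n/2}Z_0\to1$ and
$\EE_0Q\to\langle Q(0)\rangle$. By Proposition \ref{prop1},
\[
\Phi(t)\ge\lim_{\tau\to0}\Phi(\tau)\ge e^{-\langle Q(0)\rangle}.
\]
Together with (\ref{meanQ}) and (\ref{Phit}), this is (\ref{refined}).
\end{proof}

%=================================================================
\section{Lower Bound for the Heat Trace}

We now prove Theorem \ref{thm1}. The Abelian flow is linear and always exists. The
non-Abelian flow can develop singularities when $n\ge5$. We avoid them by running
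the flow only for connections with constant coefficients, and reducing the general
case to that one.

\subsection{Abelian Fields}

Let $N=1$. Choose the axes so that $B$ is diagonal, with entries $b_\mu$. Then
$\langle G_\mu\rangle=b_\mu^2$. Define
\[
F(\tau)=\exp\Big(\sum_\mu\int_\tau^t ds\,c_\mu(s)\,\partial_\mu^2\Big)F,
\qquad
a_\nu(\tau)=\int_\tau^t ds\sum_\mu c_\mu(s)\,\partial_\mu F_{\mu\nu}(s).
\]
The form $F(\tau)$ is closed, so
$\partial_\alpha F_{\mu\nu}-\partial_\nu F_{\mu\alpha}=\partial_\mu F_{\alpha\nu}$.
This shows that the curvature of $\nabla+ia(\tau)$ is $F(\tau)$. Thus $a$ solves
(\ref{flowA}).

The heat semigroup does not increase the $L^2$ norm of any component of $F$.
Therefore $\langle G_\mu(\tau)\rangle\le b_\mu^2$, and (\ref{refined}) gives
(\ref{mainab}).

\subsection{Connections with Constant Coefficients}

Let ${\cal S}$ be trivial of rank $d$, and let $\nabla_\mu=\partial_\mu+iX_\mu$.
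Suppose that $X_\mu$ and $V$ are constant Hermitian matrices. Then
$F_{\mu\nu}=i[X_\mu,X_\nu]$, and the Fourier transform gives
\begin{equation}\label{Wmatrix}
W(t)=\left(\frac t\pi\right)^{n/2}\frac1d\int_{\RR^n}d\xi\,
\tr\exp\Big(-t\sum_\mu(X_\mu+\xi_\mu)^2-tV\Big).
\end{equation}
The Yang--Mills flow is the ordinary differential equation
\begin{equation}
\frac{dX_\nu}{ds}=\sum_\mu\nabla_\mu F_{\mu\nu}=-\sum_\mu[X_\mu,[X_\mu,X_\nu]].
\end{equation}
Along it,
\begin{equation}\label{decay}
\frac{d}{ds}\sum_\nu\langle X_\nu^2\rangle=-2\sum_{\mu,\nu}\langle F_{\mu\nu}^2\rangle,
\qquad
\frac{d}{ds}\sum_{\mu,\nu}\langle F_{\mu\nu}^2\rangle
=-4\sum_\nu\Big\langle\Big(\sum_\mu\nabla_\mu F_{\mu\nu}\Big)^2\Big\rangle .
\end{equation}
The first identity shows that the solution exists for all $s\ge0$.

Take all $b_\mu$ equal to $b$, and denote the common value of the $c_\mu$ by $c$.
The substitution $s=\int_\tau^t c$ gives a solution of (\ref{flowA}). By the
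second identity in (\ref{decay}), $\sum_\mu\langle G_\mu(\tau)\rangle\le nb^2$.
Hence (\ref{refined}) proves (\ref{main}) for constant coefficients, in every
rank.

\subsection{Trivial Bundles}

Next, let ${\cal S}$ be trivial and $\nabla_\mu=\partial_\mu+iA_\mu$, with $A_\mu$
and $V$ smooth and periodic. Let $P_k$ be the projection onto the sections
$e^{ik\cdot x}v$, $v\in\CC^N$. Put
\[
{\cal K}_R=\{k\in\Lambda^*:|k|\le R\},\qquad
P=\sum_{k\in{\cal K}_R}P_k,\qquad d=\Tr P .
\]
The operators $C_\mu=(1-P)A_\mu P$ are bounded uniformly in $R$. Their
Hilbert--Schmidt norms satisfy
\[
\|C_\mu\|_2^2=\sum_{q\in\Lambda^*}\|\hat A_\mu(q)\|_2^2\;
\#\{k\in{\cal K}_R:k+q\notin{\cal K}_R\}=o(d)
\]
as $R\to\infty$, by dominated convergence.

On the range of $P$ define the $d\times d$ matrices
\begin{equation}
X_\mu=P(-i\nabla_\mu)P,\qquad V_R=PVP+\sum_\mu C_\mu^*C_\mu .
\end{equation}
Since $P$ commutes with $\partial_\mu$, we have
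$(X_\mu+\xi_\mu)(X_\nu+\xi_\nu)=P\Pi_\mu\Pi_\nu P-C_\mu^*C_\nu$. Consequently,
\begin{align}
i[X_\mu,X_\nu]&=PF_{\mu\nu}P-i(C_\mu^*C_\nu-C_\nu^*C_\mu),\label{comm}\\
\sum_\mu(X_\mu+\xi_\mu)^2+V_R&=P\LL(\xi)P .\label{compr}
\end{align}
Let $b_R$ and $W_R$ be the quantities $b$ and $W$ for these constant coefficients.
We have
\[
\|PF_{\mu\nu}P\|_2^2\le\Tr PF_{\mu\nu}^2P=d\,\langle F_{\mu\nu}^2\rangle,
\qquad \Tr PVP=d\,\langle V\rangle .
\]
Using (\ref{comm}) and the estimates for $C_\mu$, we find
\begin{equation}\label{limits}
\limsup_{R\to\infty}b_R\le b,\qquad
\lim_{R\to\infty}\frac1d\tr V_R=\langle V\rangle .
\end{equation}

We claim that $W_R(t)\le W(t)$. Jensen's inequality in an eigenbasis of
(\ref{compr}) gives
\[
\tr e^{-tP\LL(\xi)P}\le\Tr Pe^{-t\LL(\xi)}=\sum_{k\in{\cal K}_R}g(\xi+k),
\qquad g(\xi)=\Tr P_0e^{-t\LL(\xi)},
\]
where the first trace is over the range of $P$. By (\ref{bloch}),
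\[
\int_{\RR^n}d\xi\,g(\xi)=\int_{M^*}d\xi\,\Tr e^{-t\LL(\xi)}
=N\left(\frac\pi t\right)^{n/2}W(t).
\]
The set ${\cal K}_R$ has $d/N$ elements, so the claim follows from
(\ref{Wmatrix}).

We now apply (\ref{main}) to $X_\mu$ and $V_R$ and let $R\to\infty$. The function
$x/\sinh x$ is decreasing for $x\ge0$. Hence (\ref{limits}) gives (\ref{main}) for
$\nabla$ and $V$.

\subsection{General Bundles}

The lift of ${\cal S}$ to $\RR^n$ is trivial. There we may write
$\nabla_\mu=\partial_\mu+iA_\mu$, with $A_\mu$ smooth but not necessarily periodic.
We restore periodicity by folding.

For large $L$, let $f$ be the convolution of ${\rm dist}(\,\cdot\,,2L\ZZ)$ with an
even non-negative mollifier supported in $[-1,1]$. Pull back the connection and
the potential by the map
\[
\pi_L(x)=(f(x_1),\dots,f(x_n)).
\]
This gives smooth data on the trivial bundle over $\RR^n/2L\ZZ^n$. Since
$|f'|\le1$, their curvature and potential are bounded uniformly in $L$.

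The hyperplanes $x_\mu\in L\ZZ$ divide the new torus into $2^n$ cubes. After a
margin of width one is removed, $\pi_L$ maps each cube isometrically onto
$[1,L-1]^n$. The functions $\tr F_{\mu\nu}^2$ and $\tr V$ of the original data are
$\Lambda$-periodic. Hence the values of $b$ and $\langle V\rangle$ for the folded
data converge to the original ones as $L\to\infty$.

The same is true of $W(t)$. Indeed, by the covariant Feynman--Kac formula
\cite{guneysu}, $(4\pi t)^{n/2}U(t|x,x)$ is the expectation of a matrix over
Brownian loops based at $x$. This matrix has norm at most $e^{t\|V\|_\infty}$ and
depends only on the data along the loop. Suppose that $x$ is at distance at least
$\sqrt L+1$ from the hyperplanes. Then the expectation for the folded data at $x$
and the expectation for the original data at $\pi_L(x)$ differ by at most
\[
2e^{t\|V\|_\infty}\,
{\rm Prob}\big(\text{the loop leaves the ball of radius $\sqrt L$ about $x$}\big).
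\]
This tends to zero, and the remaining points $x$ fill a vanishing fraction of the
volume. Passing to the limit proves (\ref{main}) in general.

\subsection{The Case of Equality}

Let $V=0$, and suppose that equality holds at some $t>0$. We first show that the
right-hand side of (\ref{mono}) vanishes at $\tau=t$, where $K=t\LL(\xi)$.

In case (b), the function $\Phi$ of Section 5.1 is non-decreasing, its limit at
zero is at least one, and $\Phi(t)=1$. Hence $\Phi'(t)=0$.

In case (a), take all $b_\mu=b$. Let $a(\tau)$ and $Q(\tau)$ be the families that
are linear in $t-\tau$, vanish at $\tau=t$, and satisfy (\ref{flowA}) and
(\ref{flowQ}) at $\tau=t$. Then $\langle Q(\tau)\rangle=0$. The connection moves
in the direction of the negative gradient of the Yang--Mills action. So for
$\tau$ slightly less than $t$ its action is at most the original one. Applying
(\ref{main}) at time $\tau$ to $\nabla(\tau)$ and the potential $Q(\tau)/\tau$, we
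get $\Phi(\tau)\ge1=\Phi(t)$. Thus $\Phi'(t)\le0$, and Proposition \ref{prop1}
gives $\Phi'(t)=0$.

In both cases, strict concavity of $\chi$ implies that $\omega^2=t^2b_\mu^2$
almost everywhere with respect to $m_\mu$. By (\ref{measure}), for almost every
$\xi$ the two sides of
\begin{equation}\label{osc}
[\LL(\xi),[\LL(\xi),\Pi_\mu]]=4b_\mu^2\,\Pi_\mu
\end{equation}
have the same matrix elements in the eigenbasis. They are therefore equal as
differential operators.

We have $[\LL(\xi),\Pi_\mu]=i\sum_\nu\{\Pi_\nu,F_{\mu\nu}\}$. The second-order part
of the left-hand side of (\ref{osc}) is thus
$4\sum_{\alpha,\nu}(\nabla_\alpha F_{\mu\nu})\Pi_\alpha\Pi_\nu$. Its vanishing means
that $\nabla_\alpha F_{\mu\nu}$ is totally antisymmetric. The Bianchi identity then
gives $\nabla F=0$, and (\ref{osc}) reduces to
\[
\sum_\alpha F_{\mu\alpha}F_{\nu\alpha}=b_\mu^2\delta_{\mu\nu}.
\]

Conversely, if $\nabla F=0$, the endomorphisms $F_{\mu\nu}$ commute with each
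other. Over $\RR^n$ the bundle then splits into line bundles with constant fields.
Under the stated conditions, Schwinger's formula (\ref{J}) gives equality. This
completes the proof of Theorem \ref{thm1}.

%=================================================================
\section{Eigenvalue Sums in Self-dual Fields}

We turn to Theorem \ref{thm2}. The left-hand side of (\ref{BLY}) is the supremum
of $\sum_j(z-\|\nabla u_j\|^2)$ over finite orthonormal families of smooth
compactly supported sections. We may therefore assume that $\Omega$ is bounded and
smooth, and that the connection is smooth up to the boundary. After a reflection,
we may also assume that $F$ is self-dual.

\subsection{Three Sum Rules}

In this section $\Pi_\mu=-i\nabla_\mu$. Let $\psi_j$ be an orthonormal basis of
eigensections of $\LL_\Omega$, with eigenvalues $\lambda_j>0$. Put
\begin{equation}
\sigma_{jk}=\sigma_{kj}=\sum_\mu|(\psi_j,\Pi_\mu\psi_k)|^2 .
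\end{equation}

\begin{lemma}\label{lem2}
We have $\sigma_{jk}=0$ whenever $\lambda_j=\lambda_k$. With these terms omitted,
for every $j$,
\begin{equation}\label{three}
\sum_k\sigma_{jk}=\lambda_j,\qquad
\sum_k\frac{\sigma_{jk}}{\lambda_k-\lambda_j}=1,\qquad
\sum_k\frac{\sigma_{jk}}{\lambda_k}\le1 .
\end{equation}
\end{lemma}

\begin{proof}
The first relation is Parseval's identity. The section $x_\mu\psi_k$ lies in the
domain of $\LL_\Omega$, and $[\LL_\Omega,x_\mu]=-2i\Pi_\mu$. Hence
\[
\sigma_{jk}=\frac14(\lambda_k-\lambda_j)^2\sum_\mu|(\psi_j,x_\mu\psi_k)|^2 .
\]
For each of the four coordinates,
\[
\sum_k(\lambda_k-\lambda_j)|(\psi_j,x_\mu\psi_k)|^2
=\|\nabla(x_\mu\psi_j)\|^2-\lambda_j\|x_\mu\psi_j\|^2=1 .
\]
This proves the vanishing statement and the second relation.

Only the third relation uses self-duality. Let $e_1,e_2,e_3$ be the Pauli matrices
multiplied by $i$, and let $e_4=1$. Then $e_\mu^*e_\nu-\delta_{\mu\nu}$ is traceless,
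antisymmetric and anti-self-dual in $\mu,\nu$. Its contraction with $F_{\mu\nu}$
vanishes. Therefore the operator $D=\sum_\mu\Pi_\mu\otimes e_\mu$ satisfies
\[
D^*D=\sum_\mu\Pi_\mu^2\otimes1 .
\]
Let $\eta_1,\eta_2$ be the standard basis of $\CC^2$. Since the $\psi_k$ vanish on
the boundary, integration by parts shows that the sections
$\lambda_k^{-1/2}D(\psi_k\otimes\eta_l)$ are orthonormal. Apply Bessel's inequality
to $\psi_j\otimes\eta_1$ and $\psi_j\otimes\eta_2$ and add the results. Using
$\tr e_\mu^*e_\nu=2\delta_{\mu\nu}$, we obtain
\[
2\ge\sum_k\frac1{\lambda_k}\Big\|\sum_\mu(\psi_j,\Pi_\mu\psi_k)\,e_\mu\Big\|_2^2
=2\sum_k\frac{\sigma_{jk}}{\lambda_k}. \qedhere
\]
\end{proof}

\subsection{Evaluation of the Riesz Mean}

Let $R_\gamma(z)=\sum_j(z-\lambda_j)_+^\gamma$. For $z$ outside the spectrum define
\begin{align}
\beta(z)&=\sum_{\lambda_j<z<\lambda_k}\sigma_{jk}\,
\frac{(z-\lambda_j)(\lambda_k-z)}{\lambda_k-\lambda_j},\\
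\phi(z)&=\sum_{\lambda_j<z<\lambda_k}\sigma_{jk}
\left(\frac1{\lambda_j}-\frac1{\lambda_k}\right).
\end{align}
In both series the summand is antisymmetric in $j,k$. We may therefore drop the
restriction $\lambda_k>z$, since the finitely many added terms cancel. Lemma
\ref{lem2} then gives
\begin{equation}\label{HSid}
\beta(z)=zR_1(z)-2R_2(z),\qquad
\phi(z)=\sum_{\lambda_j<z}\Big(1-\sum_k\frac{\sigma_{jk}}{\lambda_k}\Big).
\end{equation}
The first formula is the Harrell--Stubbe identity. The second shows that
\emph{$\phi$ is non-decreasing}.

Put $C=N\vol\Omega/(96\pi^2)$. Weyl's law gives $R_1(z)\sim Cz^3$ and
$R_2(z)\sim Cz^4/2$. In particular, the constant in (\ref{BLY}) cannot be lowered.
Since $R_2'=2R_1$, the first formula in (\ref{HSid}) implies
$(R_2/z^4)'=2\beta/z^5$. Integrating from $z$ to infinity, we find
\begin{equation}\label{deficit}
Cz^3-R_1(z)=4z^3\int_z^\infty\frac{ds}{s^5}\,\beta(s)-\frac{\beta(z)}{z}.
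\end{equation}

We must show that this is non-negative. By continuity and scaling, we may assume
that $z=1$ and that $1$ is not an eigenvalue. We use the variables
\[
r=1/s,\qquad x=1/\lambda_j,\qquad y=1/\lambda_k .
\]
For $y<r<x$ put
\begin{equation}\label{uv}
u(r)=\frac{(x-r)(r-y)}{x-y},\qquad v(r)=x-y,
\end{equation}
and let $u(r)=v(r)=0$ for all other $r$. Then
\[
r^2\beta(1/r)=\sum_{\lambda_j<\lambda_k}\sigma_{jk}\,u(r),\qquad
\phi(1/r)=\sum_{\lambda_j<\lambda_k}\sigma_{jk}\,v(r).
\]
In Appendix A we show that each pair satisfies
\begin{equation}\label{pair}
4\int_0^1dr\,r\,u(r)-u(1)\ge\frac23\int_0^1dr\,r\,v(r)-\frac13v(1).
\end{equation}
Multiply (\ref{pair}) by $\sigma_{jk}$ and sum over the pairs. This is legitimate
because $u,v\ge0$, and $\beta(1)$ and $\phi(1)$ are finite. By (\ref{deficit}),
\[
C-R_1(1)\ge\frac23\int_0^1dr\,r\,\big[\phi(1/r)-\phi(1)\big]\ge0 ,
\]
where the last step uses the monotonicity of $\phi$. This proves (\ref{BLY}). The
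assertion about $\gamma<1$ is proved in Appendix B.

%=================================================================
\section{Conclusions}

In the expansion of \cite{AF}, the Schwinger factor is the leading term for a
nearly homogeneous background. We have shown that in flat space it also has an
exact meaning for arbitrary periodic backgrounds. Evaluated at the root mean
square field, it bounds the heat trace from below at all times. Hence the
constant-field Lagrangian bounds the full one-loop scalar effective action,
however inhomogeneous the field is. For self-dual fields we have also proved the
sharp diamagnetic bound for sums of eigenvalues.

Three limitations should be stated. The base manifold is flat, because the
normalization of the measures $m_\mu$ uses the Bloch parameter. For non-Abelian
fields we have proved (\ref{main}) but not the finer form (\ref{mainab}), and in
odd dimensions (\ref{main}) is not attained by any non-zero field. Finally,
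Theorem \ref{thm2} does not settle the Berezin--Li--Yau problem for all fields,
since our proof of the third relation in (\ref{three}) requires self-duality.

%=================================================================
\section*{Appendix A. An Elementary Inequality}

We prove (\ref{pair}) for $0<y<x$ with $x,y\ne1$.

If $y>1$, both sides vanish. If $x<1$, both sides equal $\frac13(x+y)(x-y)^2$.

It remains to consider $y<1<x$. Put $p=1-y$ and $q=x-1$. The right-hand side of
(\ref{pair}) is $-\frac13(p+q)(1-p)^2$. The difference of the two sides, multiplied
by $p+q$, is therefore
\[
4\int_y^1dr\,r(x-r)(r-y)-pq+\frac13(p+q)^2(1-p)^2 .
\]
We have $x-r\ge q$ on the interval of integration, and
\[
\int_y^1dr\,r(r-y)=\frac{p^2}2-\frac{p^3}6,\qquad (p+q)^2\ge4pq .
\]
Hence the expression is at least
\[
pq\left[2p-\frac23p^2-1+\frac43(1-p)^2\right]
=\frac{pq}{3}\left[p^2+(1-p)^2\right]>0 .
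\]

%=================================================================
\section*{Appendix B. Optimality of the Exponent}

We argue as in \cite{FLW}. Take $N=1$ and the constant self-dual field with
$F_{12}=F_{34}=1/2$. Its Landau levels are $k=1,2,\dots$, and the level $k$ has
$k/(16\pi^2)$ states per unit volume. On cubes whose side tends to infinity,
$\Tr(z-\LL_\Omega)_+^\gamma/\vol\Omega$ converges to
\[
\frac1{16\pi^2}\sum_{k\ge1}k\,(z-k)_+^\gamma .
\]
The semiclassical value is obtained by replacing the sum with the integral, which
equals $z^{\gamma+2}/[(\gamma+1)(\gamma+2)]$.

Let $0\le\gamma<1$ and $z=l+\theta$, with $l$ an integer and $0<\theta<1$ fixed. As
$l\to\infty$, the Euler--Maclaurin formula gives
\begin{align*}
\sum_{k\ge1}k\,(z-k)_+^\gamma
&=z\sum_{j=0}^{l}(j+\theta)^\gamma-\sum_{j=0}^{l}(j+\theta)^{\gamma+1}\\
&=\frac{z^{\gamma+2}}{(\gamma+1)(\gamma+2)}+z\,\zeta(-\gamma,\theta)+O(z^\gamma),
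\end{align*}
where $\zeta$ is the Hurwitz zeta function. The function
$\theta\mapsto\zeta(-\gamma,\theta)$ has mean zero on $(0,1)$ and does not vanish
identically. It is therefore positive for some $\theta$. For this $\theta$ and
large $l$, the semiclassical bound fails on all sufficiently large cubes.

%=================================================================
\end{document}
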